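\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}

\newcommand{\bbC}{{\mathbb C}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\bbP}{{\mathbb P}}
\newcommand{\Oh}{{\mathcal O}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\tensor}{\otimes}
\newcommand{\isom}{\cong}

\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Nm}{Nm}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{thm}{Theorem}
\newtheorem{conj}{Conjecture}
\newtheorem{cor}{Corollary}

\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}

\title[Semistable ACM bundles on general hypersurfaces]{Semistable ACM
bundles on general hypersurfaces and a conjecture of Ravindra-Tripathi}
\author{Claude}
\date{Autonomous unpublished manuscript}

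\begin{abstract}
We prove that a non-split, semistable, arithmetically Cohen-Macaulay
bundle on a general hypersurface of dimension $n$ and degree $d\geq n$
has rank at least $n^{(1/2-o(1))n}$. In large dimension this
establishes the generic Buchweitz-Greuel-Schreyer conjecture for
semistable bundles, with a superexponential bound in place of the
predicted exponential one. We deduce a lower bound for the Ulrich
complexity of a general hypersurface, and an extension theorem of
Griffiths-Harris type in codimension two.
\end{abstract}
\maketitle

\section{Introduction}
All varieties are defined over $\bbC$. A statement holds for a {\it
general} hypersurface if it holds on a non-empty Zariski open subset of
the space of forms of the given degree. Unless otherwise stated,
$X\subset\bbP^{n+1}$ is a smooth hypersurface of dimension $n\geq 3$
and degree $d\geq 2$.

Looking for a Noether-Lefschetz theorem in codimension two, Griffiths
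and Harris \cite{GH} asked whether every curve on a very general
threefold of degree at least $6$ in $\bbP^4$ is cut out by a surface.
Voisin \cite{V} showed that the answer is no, and there are
counterexamples in every higher dimension as well \cite{MPR3}.

Part of this failure is accounted for by vector bundles. A bundle $E$
on $X$ is {\it arithmetically Cohen-Macaulay} (ACM) if
$\HH^i(X,E(t))=0$ for $0<i<n$ and all $t\in\bbZ$. It is {\it split} if
it is a direct sum of line bundles $\Oh_X(t)$. The syzygies of an ACM
subscheme of codimension two in $X$ form an ACM bundle, and when this
bundle splits the subscheme extends to $\bbP^{n+1}$. Non-split ACM
bundles exist on every $X$, so the Noether-Lefschetz problem in higher
rank is to find how large their rank has to be. Buchweitz, Greuel and
Schreyer \cite{BGS} conjectured that it is at least
$2^{\lfloor (n-1)/2\rfloor}$. On a general hypersurface more is
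expected.

\begin{conj}[Ravindra-Tripathi, \cite{RT}]\label{gbgs}
On a general hypersurface of dimension $n$ and sufficiently high
degree, every ACM bundle of rank less than $2^{\lfloor(n+1)/2\rfloor}$
is split.
\end{conj}

The rank two case is due to Ravindra \cite{R} and to Mohan Kumar, Rao
and Ravindra \cite{MPR1,MPR2}, and rank three bundles on fourfolds are
treated in \cite{RT}.

Our purpose is to show that, unless $E$ is very unstable, the true
threshold grows faster than any exponential function of $n$. We
normalise slopes by $\mu(\Oh_X(1))=1$, and write $\mu_{\max}(E)$ and
$\mu_{\min}(E)$ for the extreme slopes in the Harder-Narasimhan
filtration. Semistable means slope semistable, and $E$ is {\it simple}
if its only endomorphisms are scalars.

\begin{thm}\label{main}
For every $\epsilon>0$ there is a constant $c>0$ with the following
property. Let $X\subset\bbP^{n+1}$ be a general hypersurface of degree
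$d$, and let $E$ be a non-split ACM bundle on $X$ with
$\mu_{\max}(E)-\mu_{\min}(E)\leq Ld$, where $L\geq 1$. Then
$$\rank E\ \geq\
\left(\frac{c\,\min(n,d)^{1/2-\epsilon}}{L\log n}\right)^{n}.$$
For a simple, non-split ACM bundle the inequality holds with $L=1$.
\end{thm}

Applying this with $\epsilon/2$ in place of $\epsilon$, we get

\begin{cor}\label{semistable}
Let $0<\epsilon<1/2$, let $n$ be sufficiently large in terms of
$\epsilon$, and let $X\subset\bbP^{n+1}$ be a general hypersurface of
degree $d\geq n$.
\begin{itemize}
\item[a)] Every semistable or simple ACM bundle on $X$ of rank less
than $n^{(1/2-\epsilon)n}$ is split.
\item[b)] Conjecture \ref{gbgs} holds for all ACM bundles on $X$ with
$\mu_{\max}-\mu_{\min}\leq n^{1/2-\epsilon}d$.
\end{itemize}
\end{cor}

An {\it Ulrich} bundle of rank $r$ on $X$ is one with a resolution
$0\to\Oh_{\bbP^{n+1}}(-1)^{rd}\to\Oh_{\bbP^{n+1}}^{rd}\to E\to 0$. Such
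bundles are ACM, semistable and non-split, and they exist on every $X$
by \cite{HUB}. Their least rank is the {\it Ulrich complexity} of $X$.

\begin{cor}\label{ulrich}
If $n$ is sufficiently large and $d\geq(\log n)^4$, then a general
hypersurface of dimension $n$ and degree $d$ has Ulrich complexity at
least $d^{n/5}$.
\end{cor}

For subschemes, we obtain the following positive answer to the question
of Griffiths and Harris.

\begin{cor}\label{extend}
Let $0<\epsilon<1/2$ and $L\geq 1$, let $n$ be sufficiently large in
terms of these, and let $X\subset\bbP^{n+1}$ be a general hypersurface
of degree $d\geq n$. Let $Y\subset X$ be an ACM subscheme of
codimension two whose homogeneous ideal in $X$ is generated by at most
$n^{(1/2-\epsilon)n}$ forms of degree at most $Ld$. Then $Y=X\cap Z$
for an ACM subscheme $Z\subset\bbP^{n+1}$ of codimension two.
\end{cor}

Neither hypothesis of Theorem \ref{main} can be omitted. For even $d$,
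the pull-back of a spinor bundle under a general endomorphism of
$\bbP^{n+1}$ given by forms of degree $d/2$ is a semistable, non-split
ACM bundle of rank $2^{\lfloor(n-1)/2\rfloor}$ on a special
hypersurface of degree $d$. On the other hand, the Koszul complex of a
point of $X$ gives a non-split ACM bundle of rank $2^{n-1}$ on every
$X$ (see \cite{BGS}).

Here is an outline of the proof. Let $S$ be the coordinate ring of
$\bbP^{n+1}$ and $r$ the rank of $E$. The endomorphisms of the matrix
factorisation of $E$ form a $2$-periodic complex $\cA$ of free
$S$-modules. Let $J\subset S$ be the annihilator of its homology. As
$X$ is general, $E$ deforms with $X$, and so $J$ contains every form of
degree $d$. Thus each homology class is killed within $d$ degrees. Using
pure resolutions, we show that this forces a much larger amount of
homology to appear further along the complex. The process can be
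repeated about $n/\log n$ times, and for $d\geq n$ and bounded $L$ it
produces homology of length about $n^{2n}\ell(S/J)$. In the other
direction, restriction to a curve in the cone over $X$ and Lech's
inequality bound this length by about $r^2n^n\ell(S/J)$. Comparing the
two estimates gives the theorem.

\subsection*{Comparison with earlier results:}
In arbitrary rank, splitting theorems on general hypersurfaces are
known for globally generated bundles with small first Chern class
\cite{RR} or small regularity \cite{LRR}. Erman \cite{Er2} proved the
conjecture of \cite{BGS} for polynomials which are generic in a
different sense, defined in terms of strength.

More is known about Ulrich bundles. The bound $\sqrt{n+2}-1$ of
Bl\"aser, Eisenbud and Schreyer \cite{BES} was improved to a linear one
by Lopez, Raychaudhury and Takahashi \cite{LRT}. Recently Dhillon,
Ramanathan and Visscher \cite{DRV} showed that on every smooth $X$ the
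rank is divisible by $\prod_{p\mid d}p^{\lfloor s/(p-1)\rfloor}$, where
$s=\lfloor(n-1)/2\rfloor$. This gives the bound of \cite{BGS} for even
$d$, but no condition if, say, $d$ is a prime larger than $n$. On a
general $X$ one can also count parameters. That gives a good bound when
$d$ is much larger than $n$, and we use it in that range for Corollary
\ref{ulrich}, but it is at most exponential when $d=O(n)$.

\begin{remark}
We do not prove Conjecture \ref{gbgs} in full. Theorem \ref{main} gives
no information when $n$ is small, or when $\mu_{\max}-\mu_{\min}$ is of
the order of $d\sqrt n$ or more. We do not know whether the exponent
$1/2$ is optimal.
\end{remark}

\section{Preliminaries}
\subsection{Reductions}\label{reductions}
Put $N=n+2$ and $S=\bbC[x_1,\dots,x_N]$, with irrelevant ideal $\fm$.
Let $f$ be the equation of $X$ and $R=S/(f)$. Lengths are denoted by
$\ell$.

Let $E$ be a non-split ACM bundle of rank $r$ on $X$. Then
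$M=\bigoplus_t\HH^0(X,E(t))$ is a non-free maximal Cohen-Macaulay
$R$-module, which is locally free of rank $r$ away from $\fm$. Its
minimal resolution over $S$ is
$$0\to F_1=\bigoplus_{l=1}^m S(-b_l)\xrightarrow{\ \Phi\ }
F_0=\bigoplus_{k=1}^m S(-a_k)\to M\to 0,$$
and $\det\Phi$ is a non-zero scalar multiple of $f^r$. There is a map
$\Psi:F_0(-d)\to F_1$ with $\Phi\Psi=f\cdot\id$ and
$\Psi\Phi=f\cdot\id$ (see \cite{Ei}). We call
$$w(E)=\max_l b_l-\min_k a_k$$
the {\it width} of $E$.

\begin{lemma}\label{width}
We have $m\leq rd$, and all the $a_k$ and $b_l$ lie in an interval of
length $w(E)$. Moreover $w(E)\leq d+\mu_{\max}(E)-\mu_{\min}(E)$, and
$w(E)\leq d$ if $E$ is simple.
\end{lemma}

\begin{proof}
The entries of $\Phi$ lie in $\fm$, so $m\leq\deg\det\Phi=rd$. Each row
and each column has a non-zero entry. Hence each $a_k$ is less than
some $b_l$, and each $b_l$ is greater than some $a_k$. This gives the
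second assertion.

Each generator of $M$ defines an injection $\Oh_X(-a_k)\to E$, so
$-a_k\leq\mu_{\max}$. The $l$-th row of $\Psi$ defines a map
$E\to\Oh_X(d-b_l)$. If this map were zero, the row would be of the form
$fv$, and $v\Phi$ would be a standard basis vector, contradicting
minimality. So $\mu_{\min}\leq d-b_l$, and the bound on $w(E)$ follows.

Finally, the composite $E\to\Oh_X(d-b_l)\to E(d-b_l+a_k)$ is non-zero.
If $b_l-a_k>d$, multiplying it by a form gives a non-zero endomorphism
which vanishes along a divisor, so $E$ is not simple.
\end{proof}

Define $F_i$ for all $i\in\bbZ$ by $F_{i+2}=F_i(-d)$, and let
$D:F_i\to F_{i-1}$ be $\Phi$ for odd $i$ and $\Psi$ for even $i$. Put
$$\cA_j=\Hom_S(F_0,F_j)\oplus\Hom_S(F_1,F_{j+1}),$$
and view its elements as $2$-periodic families of maps
$\theta:F_i\to F_{i+j}$. As $D^2=f$, the formula
$\partial\theta=D\theta-(-1)^j\theta D$ makes $\cA$ a complex of graded
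free $S$-modules, with $\cA_{j+2}=\cA_j(-d)$. By Lemma \ref{width},
\begin{equation}\label{lowest}
(\cA_j)_t=0\qquad\text{for}\quad t<(j-1)d/2-w(E).
\end{equation}
We write $H_j$ for the homology of $\cA$, and $h(j,t)=\dim(H_j)_t$.

For an $R$-module $P$, let $T^0(P)$ and $T^1(P)$ be the even and odd
cohomology of the periodic complex $\Hom_S(F_\bullet,P)$. Note that
$T^0(P)$ is a quotient of $\Hom_R(M,P)$. Composition with $F_0\to M$
gives, up to signs, a surjection of complexes
$\cA\to\Hom_S(F_\bullet,M)$ with contractible kernel. So, ignoring
gradings, $H_0\isom T^0(M)$ and $H_1\isom T^1(M)$. The first of these
is the endomorphism ring of $M$ modulo the maps which factor through a
free $R$-module.

Let $J\subset S$ be the annihilator of the class of $\id$ in $H_0$. It
is a homogeneous ideal, it is proper because $M$ is not free, and
$S/J\subset H_0$. If $y\in J$, then $y\cdot\id=D\theta+\theta D$ for
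some $\theta\in\cA_1$. Hence $J$ annihilates $T^0(P)$ and $T^1(P)$ for
every $P$, and in particular all the $H_j$.

The generality of $X$ is used only through the next lemma. The idea of
exploiting first order deformations in this way is taken from
\cite{MPR1}.

\begin{lemma}\label{generic}
If $f$ is general, then $\fm^d\subset J$ for every non-split ACM bundle
$E$ on $X$ with $r\leq n^n$ and $w(E)\leq 2nd$.
\end{lemma}

\begin{proof}
By Lemma \ref{width}, there are only finitely many possibilities for
the degrees $(a_k,b_l)$, up to a common shift. Fix one. The triples
$(\Phi,\Psi,f)$ with these degrees and with
$\Phi\Psi=\Psi\Phi=f\cdot\id$ form an affine algebraic set, which we
stratify by smooth varieties. By generic smoothness, the projection of
each stratum to $S_d$ is a submersion at all points lying over a
general $f$. At such a point, for every $f'\in S_d$ there are matrices
$\Phi'$, $\Psi'$ with
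$$\Phi\Psi'+\Phi'\Psi=f'\cdot\id,\qquad\Psi\Phi'+\Psi'\Phi=f'\cdot\id.$$
This says that $\partial(\Psi',\Phi')=f'\cdot\id$, so $f'\in J$.
\end{proof}

\subsection{Pure resolutions and multiplicities}
We shall use two known results. In the first, the existence is due to
Eisenbud-Fl{\o}ystad-Weyman and Eisenbud-Schreyer, and the formula to
Herzog-K\"uhl.

\begin{thm}[\cite{EFW,ES,HK}]\label{pure}
For any integers $z_0>z_1>\dots>z_N$, there is a non-zero graded
$S$-module $Q$ of finite length with a free resolution
$$0\to S(z_N)^{\beta_N}\to\cdots\to S(z_1)^{\beta_1}\to
S(z_0)^{\beta_0}\to Q\to 0.$$
The product $\beta_k\prod_{l\neq k}|z_k-z_l|$ is independent of $k$.
\end{thm}

For an $\fm$-primary ideal $I\subset S$ and a graded quotient $B$ of
$S$, let $e(I,B)$ denote the Hilbert-Samuel multiplicity of $IB_\fm$.

\begin{thm}[Lech \cite{Le}]\label{lech}
If $B$ is regular of dimension $k$, then $e(I,B)\leq k!\,\ell(B/IB)$.
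\end{thm}

For the singular ring $R$, the general form of Lech's inequality has an
extra factor $d$. Since $d$ may be arbitrarily large, we need the
following refinement, which is in the spirit of Teissier's computations
with polar curves \cite{Te}.

\begin{lemma}\label{cone}
Let $I\subset S$ be $\fm$-primary and let $x$ be a non-zero linear
form. Then
$$e(I,R)\ \leq\ N!\,\ell(S/I)+d\,(N-1)!\,\ell(S/(I,x)).$$
\end{lemma}

\begin{proof}
By Theorem \ref{lech}, it suffices to prove that
\begin{equation}\label{polar}
e(I,R)\leq e(I,S)+(d-1)\,e(I,S/(x)).
\end{equation}
Let $\widehat S$ be the completion of $S$ at $\fm$, and let
$(y_1,\dots,y_N)$ be a reduction of $I\widehat S$. Then $\widehat S$ is
free of rank $e(I,S)$ over $A=\bbC[[y_1,\dots,y_N]]$. Let $\ord$ be the
order valuation of $A$. Let $v$ run through its extensions to the
fraction field of $\widehat S$, with local degrees $n_v$. Then
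$\sum n_v=e(I,S)$. For a non-zero form $\phi\in\fm$, the $A$-module
$\widehat S/(\phi)$ is presented by a square matrix whose determinant
is the norm $\Nm(\phi)$. Therefore
$$e(I,S/(\phi))=\ord\Nm(\phi)=\sum n_v\,v(\phi).$$
So \eqref{polar} will follow if $v(f)\leq 1+(d-1)v(x)$ for each $v$.

The derivations $y_1\,\partial/\partial y_k$ do not decrease $\ord$.
Their extensions to the fraction field of $\widehat S$ do not decrease
$v$ either. Indeed, in residue characteristic zero, the completion at
$v$ lies in a field obtained from the completion at $\ord$ by making an
unramified extension and adjoining a root of $y_1$, and both operations
preserve this property. Hence $v(\partial f/\partial y_k)\geq v(f)-1$.
By the chain rule, $v(\partial f/\partial x_i)\geq v(f)-1$ for all $i$.
Since $X$ is smooth, the forms $\partial f/\partial x_i$ have no common
zero in $\bbP^{n+1}$, so $x^{d-1}$ is integral over the ideal they
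generate. Thus $(d-1)v(x)\geq v(f)-1$.
\end{proof}

\subsection{The set-up}\label{setup}
We shall deduce Theorem \ref{main} from the following statement, in
which $X$ is any smooth hypersurface. Put $\delta=\min(n,d)$.

\begin{thm}\label{core}
For every integer $K\geq 16$ there is a constant $c>0$ with the
following property. If $E$ is a non-split ACM bundle of rank $r$ on $X$
such that $\fm^d\subset J$ and $w(E)\leq Ld$, where $L\geq 1$, then
$$r\geq\left(\frac{c\,\delta^{1/2-8/K}}{L\log n}\right)^n.$$
\end{thm}

We fix $K$, $L$ and $E$ as in this theorem. The letters $c$ and $C$
denote positive constants which depend only on $K$ and may change from
line to line. Put
$$\rho=\frac{\delta}{L\log n},\qquad \gamma=2-\frac{16}{K},\qquad
g=\Big\lceil\frac dK\Big\rceil,\qquad
q=\Big\lfloor\frac{n}{K^2\log n}\Big\rfloor,\qquad p=N-q.$$
The bound in Theorem \ref{core} is at most $(c\rho)^n$, so by shrinking
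$c$ we may suppose that $\rho$ exceeds any given constant. In
particular, we may assume that $n$ is large in terms of $K$, and that
\begin{equation}\label{assume}
d\geq 4K^2\log n,\qquad q\geq 8(L+K+2),\qquad K+q\leq n,\qquad p\geq n/2.
\end{equation}
It follows that $d\leq Kg\leq(1+1/K)d$ and $g\leq d/8$.

Define the {\it level} of a pair $(j,t)\in\bbZ^2$ to be
$$u(j,t)=t-jd/2+u_0,\qquad\text{where}\quad u_0=(L+K+1)d.$$
By \eqref{lowest},
\begin{equation}\label{level}
(\cA_j)_t=0\qquad\text{whenever}\quad u(j,t)<Kd.
\end{equation}
Both $u(j,t)$ and $h(j,t)$ are invariant under
$(j,t)\mapsto(j+2,t+d)$. {\it Sums over pairs $(j,t)$ are always taken
modulo this translation, and terms with $h(j,t)=0$ are omitted.} Set
$$U=qd/8,\qquad\qquad\Lambda=\sum_{u(j,t)\leq U+d}h(j,t).$$
The proof of Theorem \ref{core} has three steps.
\begin{enumerate}
\item[Step 1.] Homology classes which are killed by all forms of a
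given degree force new homology to appear.
\item[Step 2.] $\Lambda\geq(c\rho)^{\gamma n}\,\ell(S/J)$.
\item[Step 3.] $\Lambda\leq(C\delta)^n\,r^2\,\ell(S/J)$.
\end{enumerate}

\section{Proof of Theorem \ref{main}}
\subsection{Step 1: The propagation of homology}
For $u\geq 0$, let
$$G(u)=(u+1)(u+2)\cdots(u+p).$$

\begin{prop}\label{propagate}
Let $b\in\{1,K\}$, and suppose that $u=u(j,t)$ satisfies
$Kd\leq u\leq U+d$. If $\Xi\subset(H_j)_t$ is a subspace which is
annihilated by $S_{bg}$, then
$$\dim\Xi\ \leq\ \frac{G(u)}{G(u+bg)}\,
\sum_{i=1}^{q-1}n^{b+i}\,h\big(j+i,\ t+(b+i)g\big).$$
\end{prop}

\begin{proof}
Let $s=\lceil t-u\rceil$, so that $0\leq t-s\leq u$. Apply Theorem
\ref{pure} to the sequence
$$z_k=t+(b+q-1-k)g\quad(0\leq k<q),\qquad z_q=t,\qquad
z_{q+k}=s-k\quad(1\leq k\leq p).$$
Let $P_\bullet\to Q$ be the resulting resolution. Let $\cA'$ be the
complex $\cdots\to\cA_{j+1}\to\cA_j\to 0$. Its homology in position
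$j+i$ is $H_{j+i}$ for $i\geq 1$, and its homology in position $j$
contains $H_j$ as a submodule. The part of internal degree zero of the
double complex $\cA'\tensor P_\bullet$ gives a spectral sequence
$$E^1_{k,i}=\big(H_{j+i}(\cA')_{z_k}\big)^{\beta_k}\ \Longrightarrow\
H_{j+k+i}(\cA'\tensor Q)_0,$$
with differentials $d^\nu:E^\nu_{k,i}\to E^\nu_{k-\nu,\,i+\nu-1}$. We
follow the term $E_{q,0}$.

By \eqref{level}, $\cA'$ vanishes in degrees less than $s$. So
$E^1_{k,i}=0$ for $k>q$, and no non-zero differential arrives at
$E_{q,0}$. Again by \eqref{level}, $\cA_{j+q}$ vanishes in degrees less
than $t-u+qd/2$, and
$$t-u+qd/2\ \geq\ t-d+3qd/8\ >\ t+2d+qd/8\ \geq\ z_0.$$
Since $Q$ is generated in degree $-z_0$, we get
$(\cA_{j+q}\tensor Q)_0=0$. Hence $E^\infty_{q,0}=0$.

The differential $d^1$ on $E^1_{q,0}$ is a matrix of forms of degree
$z_{q-1}-z_q=bg$, so $\Xi^{\beta_q}\subset E^2_{q,0}$. The remaining
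differentials out of $E_{q,0}$ are the $d^{i+1}$ with $1\leq i\leq
q-1$, and $d^{i+1}$ takes values in a subquotient of $E^1_{q-1-i,\,i}$.
As nothing survives,
$$\beta_q\dim\Xi\ \leq\ \sum_{i=1}^{q-1}\beta_{q-1-i}\,
h\big(j+i,\ t+(b+i)g\big).$$
By the formula in Theorem \ref{pure},
$$\frac{\beta_{q-1-i}}{\beta_q}=
\frac{G(t-s)}{G(t-s+(b+i)g)}\cdot
\frac{(b+q-1)!}{(b-1)!\,(b+i)\,i!\,(q-1-i)!}.$$
The second factor is at most $(b+q)^{b+i}\leq n^{b+i}$. For
$v,\Delta\geq 0$, the ratio $G(v)/G(v+\Delta)$ increases with $v$ and
decreases with $\Delta$. So the first factor is at most
$G(u)/G(u+bg)$.
\end{proof}

\begin{remark}
Extracting inequalities from spectral sequences of this kind is the
method of Eisenbud and Schreyer \cite{ES}; see also \cite{EE}. Erman
\cite{Er1} used their theory to bound Betti numbers from below. Here
the method is applied to the homology of a complex rather than to its
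Betti numbers.
\end{remark}

\subsection{Step 2: The lower bound for $\Lambda$}
In Proposition \ref{propagate} with $b=K$, the dimension gains a factor
of about $G(u+d)/G(u)$, while the level rises by at most about $d/2$.
One therefore expects the homology to grow like $G^2$. We prove growth
like $G^\gamma$.

\begin{prop}[Step 2]\label{lower}
We have $\Lambda\geq(c\rho)^{\gamma n}\,\ell(S/J)$.
\end{prop}

\begin{proof}
Let $(j,t)$ be a pair with $h(j,t)\neq 0$ and level $u\leq U$. Then
$u\geq Kd$. Put
$$\lambda=d\,\frac{G'(u)}{G(u)}=\sum_{k=1}^p\frac{d}{u+k}.$$
By \eqref{assume} and the definition of $q$,
\begin{equation}\label{lambda}
\lambda\ \geq\ \frac{dp}{U+p}\ \geq\
\min\Big(\frac{4p}{q},\frac d2\Big)\ \geq\ 2K^2\log n.
\end{equation}
For $1\leq i<q$, let $u_i$ and $h_i$ be the values of the functions $u$
and $h$ at the pair $(j+i,\ t+(K+i)g)$. Then
\begin{equation}\label{rise}
\frac{u_i-u}{d}=\frac{(K+i)g}{d}-\frac i2\ \leq\
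1-\frac i2+\frac{3i}{K}\ \leq\ 1.
\end{equation}
We need only consider those $i$ with $h_i\neq 0$, and for these
$u_i>0$. Since $\log G$ is concave and $u\geq Kd$, we have
$$\log\frac{G(u_i)}{G(u)}\leq\lambda\,\frac{u_i-u}{d},\qquad
\log\frac{G(u+Kg)}{G(u)}\geq\sum_{k=1}^p\frac{d}{u+d+k}
\geq\Big(1-\frac1K\Big)\lambda.$$
Together with \eqref{rise} and $\gamma=2-16/K$, this gives
\begin{align*}
\log\left(\frac{G(u)}{G(u+Kg)}\cdot
\frac{G(u_i)^\gamma}{G(u)^\gamma}\right)
&\leq\lambda\left(-1+\frac1K+\gamma\Big(1-\frac i2\Big)
+\frac{6i}{K}\right)\\
&=-\lambda\left(\frac iK+(i-1)\Big(1-\frac{15}{K}\Big)\right)
\ \leq\ -2Ki\log n,
\end{align*}
where the last step uses \eqref{lambda}. Since $Kg\geq d$ and
$\fm^d\subset J$, Proposition \ref{propagate} applies with $b=K$ and
$\Xi=(H_j)_t$. As $K+i-2Ki\leq -i$, it yields
\begin{equation}\label{contract}
\frac{h(j,t)}{G(u)^\gamma}\ \leq\
\sum_{i}n^{-i}\,\frac{h_i}{G(u_i)^\gamma}.
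\end{equation}

Let $W(v)$ be the finite sum of the numbers $h(j,t)/G(u(j,t))^\gamma$
over all pairs of level at most $v$. For fixed $i$, the map
$(j,t)\mapsto(j+i,\ t+(K+i)g)$ is injective on pairs modulo
translation, and by \eqref{rise} it raises the level by at most $d$.
Summing \eqref{contract} therefore gives $W(U)\leq\frac12W(U+d)$. Hence
$$\Lambda\ \geq\ G(U)^\gamma\big(W(U+d)-W(U)\big)\ \geq\
G(U)^\gamma\,W(U).$$
The submodule $S/J\subset H_0$ lies in degrees less than $d$, hence in
levels at most $u_0+d$, and $u_0+d\leq U$ by \eqref{assume}. So
$W(U)\geq\ell(S/J)/G(u_0+d)^\gamma$.

It remains to estimate $G(U)/G(u_0+d)$. We have $U\geq c\,nd/\log n$
and $u_0+d+p\leq CL(n+d)$, while $nd/(n+d)\geq\delta/2$. Thus
$$\frac{G(U)}{G(u_0+d)}\ \geq\ \Big(\frac{U}{u_0+d+p}\Big)^p\ \geq\
(c\rho)^p.$$
We may assume that $1\leq c\rho\leq n$. Then
$(c\rho)^p\geq(c\rho)^nn^{-q}$, and $n^q\leq 2^n$. This proves the
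proposition.
\end{proof}

\subsection{Step 3: The upper bound for $\Lambda$}
The rank of $E$ enters through the following lemma.

\begin{lemma}\label{curve}
Let $\phi\in S$ be a form, possibly constant, such that $I=(J:\phi)$ is
a proper ideal. Then
$$\ell(\phi^{n+1}H_j)\leq r^2\,e(I,R)\qquad\text{for}\quad j=0,1.$$
\end{lemma}

\begin{proof}
We localise $R$ and $M$ at $\fm$. The ideal $I$ is $\fm$-primary, so we
can choose $y_0,\dots,y_n\in I$ which generate a reduction of $IR$.
They form a regular sequence on $R$ and on $M$, in any order. Put
$M_k=M/(y_1,\dots,y_k)M$. For $1\leq k\leq n$ there is an exact
sequence
$$0\to T^0(M_{k-1})/y_kT^0(M_{k-1})\to T^0(M_k)\to
\{\tau\in T^1(M_{k-1}):y_k\tau=0\}\to 0.$$
The element $\phi y_k\in J$ annihilates $T^0(M_{k-1})$ and
$T^1(M_{k-1})$. So the left hand term surjects onto $\phi
T^0(M_{k-1})$, and the right hand term contains $\phi T^1(M_{k-1})$.
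Hence
$$\ell\big(\phi^{\nu+1}T^j(M_{k-1})\big)\leq
\ell\big(\phi^{\nu}T^0(M_k)\big)\qquad(\nu\geq 0,\ j=0,1).$$
Applying this for $k=1,\dots,n$, and then using $\phi y_0\in J$, we get
$$\ell(\phi^{n+1}H_j)\leq\ell\big(\phi T^0(M_n)\big)\leq
\ell\big(T^0(M_n)/y_0T^0(M_n)\big)\leq\ell(P/y_0P),$$
where $P=\Hom_R(M,M_n)$.

Now $P$ is a module over the one-dimensional Cohen-Macaulay ring
$R'=R/(y_1,\dots,y_n)$. It embeds in $M_n^{\oplus m}$, so $y_0$ is a
non-zero-divisor on it. As $M$ is locally free away from $\fm$, the
module $P$ is free of rank $r^2$ at each minimal prime of $R'$. By the
associativity formula for multiplicities,
$$\ell(P/y_0P)=r^2\,\ell(R'/y_0R')=r^2\,e(I,R).\qedhere$$
\end{proof}

\begin{prop}[Step 3]\label{upper}
We have $\Lambda\leq(C\delta)^n\,r^2\,\ell(S/J)$.
\end{prop}

\begin{proof}
Lemma \ref{curve} with $\phi=1$ gives $\Lambda\leq 2r^2e(J,R)$. If
$d\leq n$, we conclude from $e(J,R)\leq e(\fm^d,R)=d^{n+2}$. If $n\leq
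d\leq 2^n$, we conclude from Lemma \ref{cone}, which gives
$e(J,R)\leq 2^{n+1}N!\,\ell(S/J)$.

Suppose now that $d>2^n$, so that $\delta=n$. Put $\sigma=\lfloor
g/N^2\rfloor$. As $n$ is large, $\sigma\geq d/(2KN^2)$. Let $x$ be one
of the variables and $I=(J:x^\sigma)$. The lengths of the modules
$x^i(S/J)/x^{i+1}(S/J)$ are non-increasing in $i$ and add up to
$\ell(S/J)$, and the module with $i=\sigma$ is isomorphic to $S/(I,x)$.
Hence $\ell(S/(I,x))\leq\ell(S/J)/\sigma$. By Lemmas \ref{cone} and
\ref{curve},
\begin{equation}\label{persistent}
\ell\big(x^{(n+1)\sigma}H_j\big)\leq(Cn)^n\,r^2\,\ell(S/J)
\qquad(j=0,1).
\end{equation}
This also holds if $I=S$, as the left hand side is then zero.

Let $\Xi_j\subset H_j$ be the submodule annihilated by all of
$x_1^{(n+1)\sigma},\dots,x_N^{(n+1)\sigma}$, and let $\xi(j,t)$ be the
dimension of $(H_j/\Xi_j)_t$. By \eqref{persistent},
\begin{equation}\label{xi}
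\sum\xi(j,t)\leq 2N(Cn)^n\,r^2\,\ell(S/J).
\end{equation}
Since $g\geq N(n+1)\sigma$, every monomial of degree $g$ annihilates
$\Xi_j$. So for a pair with $h(j,t)\neq 0$ and level at most $U+d$,
Proposition \ref{propagate} with $b=1$ gives
$$h(j,t)\ \leq\ \xi(j,t)+\sum_{i=1}^{q-1}n^{1+i}\,
h\big(j+i,\ t+(1+i)g\big).$$
As $g\leq d/8$, the level of $(j+i,\ t+(1+i)g)$ is at most
$u(j,t)-id/4$. Multiply the inequality by $n^{-12u(j,t)/d}$, which is
at most $1$, and sum over these pairs. For
$$V=\sum_{u(j,t)\leq U+d}h(j,t)\,n^{-12u(j,t)/d}$$
we obtain
$$V\ \leq\ \sum\xi(j,t)+V\sum_{i\geq 1}n^{1-2i}\ \leq\
\sum\xi(j,t)+\frac V2.$$
Therefore
$$\Lambda\ \leq\ n^{12(U+d)/d}\,V\ \leq\ 2\,n^{3q/2+12}\sum\xi(j,t).$$
Since $n^q\leq 2^n$, the proposition follows from \eqref{xi}.
\end{proof}

\subsection{The bound on the rank}
\begin{proof}[Proof of Theorem \ref{core}]
As $E$ is not split, $\ell(S/J)>0$. Propositions \ref{lower} and
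\ref{upper} therefore give
$$r^2\ \geq\ \Big(\frac{c\,\rho^\gamma}{\delta}\Big)^n\ \geq\
\left(\frac{c\,\delta^{1-16/K}}{(L\log n)^2}\right)^n,$$
where we have used $\gamma\leq 2$ and $L\log n\geq 1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Choose an integer $K\geq\max(16,8/\epsilon)$. We shall take $c\leq 1$,
so there is nothing to prove if $L>n$ or $r>n^n$. Otherwise
$w(E)\leq 2Ld\leq 2nd$ by Lemma \ref{width}; when $E$ is simple this
holds with $L=1$. By Lemma \ref{generic}, $\fm^d\subset J$. Now apply
Theorem \ref{core} with $2L$ in place of $L$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{ulrich}]
Let $r$ be the rank of an Ulrich bundle on $X$. By Theorem \ref{main},
$r^{1/n}\geq c\,\delta^{0.49}/\log n$. For large $n$ this is at least
$d^{1/5}$, both when $(\log n)^4\leq d\leq n$ and when
$n\leq d\leq(n+1)^2$.

If $d\geq(n+1)^2$, we count parameters. The forms $f$ such that $f^r$
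is the determinant of an $rd\times rd$ matrix of linear forms make up a
constructible set of dimension at most $Nr^2d^2$. So for general $X$,
$$Nr^2d^2\ \geq\ \binom{d+n+1}{n+1}\ \geq\
\Big(\frac{d}{n+1}\Big)^{n+1}\ \geq\ d^{(n+1)/2}.$$
As $N\leq d$, this gives $r\geq d^{n/5}$ for $n\geq 25$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{extend}]
Let the ideal $I_Y\subset R$ have generators of degrees
$d_1,\dots,d_s\leq Ld$, where $s\leq n^{(1/2-\epsilon)n}$. Consider the
exact sequence
$$0\to M\to\bigoplus_{i=1}^sR(-d_i)\to I_Y\to 0.$$
Since $R/I_Y$ is Cohen-Macaulay of codimension two, $M$ is maximal
Cohen-Macaulay, and its sheaf $E$ is an ACM bundle of rank $s-1$.
Clearly $\mu_{\max}(E)\leq 0$. The Koszul relations give a generically
surjective map $\bigoplus_{i<k}\Oh_X(-d_i-d_k)\to E$, so
$\mu_{\min}(E)\geq -2Ld$. For large $n$, Theorem \ref{main}, applied
with $\epsilon/2$ and $2L$, shows that $E$ is split. Thus $M$ is free.

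By the Hilbert-Burch theorem, $I_Y$ is generated by the maximal minors
of a homogeneous $s\times(s-1)$ matrix over $R$. Lift this matrix to
$S$, and let $Z\subset\bbP^{n+1}$ be defined by the maximal minors of
the lift. Then $Z\cap X=Y$, so $\dim Z\leq\dim Y+1$. Hence $Z$ has the
expected codimension two, and is therefore ACM.
\end{proof}

\end{document}
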